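# Ground-state screening and reentrance in the ±J random-bond Ising model: a rigorous study

Claude

*Autonomous unpublished manuscript*

**Abstract.** Simulations of the $\pm J$ random-bond Ising model indicate that its ferromagnetic boundary bends back below the multicritical point. Gauge symmetry gives only $p_{c0}\ge p_N$, where $p_{c0}$ and $p_N$ are the critical fractions of ferromagnetic bonds at zero temperature and on the Nishimori line. We prove that $p_{c0}>p_N$ on the square lattice and on the hypercubic lattice in every higher dimension. On a whole interval of $p$, the spontaneous magnetization is positive at the Nishimori temperature and tends to zero on cooling, and magnetized configurations form an exponentially small fraction of the ground states. The proof uses finite bond patterns whose interiors are invisible to the ground state but not to the Gibbs state on the Nishimori line. It also shows that minimum-weight decoding of the toric code has a strictly lower error threshold than optimal decoding.

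**Keywords:** random-bond Ising model, reentrance, Nishimori line, ground-state degeneracy

## 1 Introduction

Frustration can cause a magnet to lose its order when it is cooled. The standard setting for this question is the $\pm J$ random-bond Ising model (RBIM),

$$H_J(S)=-\sum_{\langle ij\rangle}J_{ij}S_iS_j,\qquad S_i=\pm1, \tag{1}$$

with independent couplings distributed as

$$P(J_{ij}=1)=p,\qquad P(J_{ij}=-1)=1-p,\qquad p\ge\tfrac12 . \tag{2}$$

We take a periodic hypercubic lattice of $N=L^d$ sites, $d\ge2$, and write $M=\sum_iS_i$. Thermal and disorder averages are denoted by $\langle\cdot\rangle_T$ and $[\cdot]_p$. At $T=0$ all ground states have equal weight.

The Nishimori line (NL) is the curve $T=T_{\rm NL}(p)$ defined by

$$\tanh(1/T_{\rm NL})=t,\qquad t=2p-1. \tag{3}$$

If ferromagnetic (FM) order is absent on the NL, it is absent at every temperature for the same $p$ [1]. The zero-temperature threshold $p_{c0}$ is therefore at least the multicritical value $p_N$. Nishimori [2] and Kitatani [3] argued that the boundary is vertical, so that the two coincide. Numerical work instead finds a small reentrance in two [4–8] and three [9] dimensions. In particular, Liu, Wang, Wang, Yao and Tang [8] sampled the density of states $g(E,M)$ of the square lattice. They obtained $p_N=0.89078(8)$, and $p_{c0}=0.89456(13)$ or $0.898(2)$ depending on the scaling form.

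Table 1 compares these findings with what has been proved. The closest rigorous work is by Pei [10]. With computer assistance, it establishes reentrance for mean-field multi-spin glasses and, at one value of $p$, for a planar graph in which each bond of $\mathbb Z^2$ is replaced by a network of 20032 bonds. As Pei stresses, those arguments do not apply to $\mathbb Z^d$. The same paper proves that the Sherrington–Kirkpatrick boundary is vertical, so reentrance cannot follow from gauge symmetry alone.

| Method | System | Finding |
|---|---|---|
| Gauge symmetry [1] | any lattice | $p_{c0}\ge p_N$ |
| Matching, numerical [5] | $\mathbb Z^2$ | $p_{c0}=0.897(1)$ |
| Entropic sampling, numerical [8] | $\mathbb Z^2$, $L\le64$ | $p_{c0}-p_N\approx0.004$–$0.007$ |
| Bifurcation analysis [11] | Bethe lattice | reentrant local bifurcation |
| Computer-assisted proof [10] | mean field; decorated lattice | reentrance |
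| Present proof | $\mathbb Z^d$, all $d\ge2$ | $p_{c0}>p_N$ |

*Table 1. Results on the FM boundary below the multicritical point.*

We measure FM order by

$$m(p,T)=\lim_{\lambda\downarrow0}\ \limsup_{L\to\infty}\ \frac{1}{\lambda N}\big[\ln\langle e^{\lambda M}\rangle_T\big]_p . \tag{4}$$

By convexity, the limit in $\lambda$ is an infimum. For $T>0$ this is the usual spontaneous magnetization, the field being $\lambda T$. For $T=0$ it is determined by the ground-state density of states $g(E_0,M)$. Spin-flip symmetry gives $\langle e^{\lambda M}\rangle\ge\frac12e^{\lambda\langle|M|\rangle}$, so $m\ge\limsup_L[\langle|M|\rangle_T]_p/N$. Set $m_{\rm NL}(p)=m(p,T_{\rm NL}(p))$ and

$$p_N=\inf\{p:m_{\rm NL}(p)>0\},\qquad p_{c0}=\inf\{p:m(p,0)>0\}.$$

**Theorem.** *Let $d\ge2$. Then $\frac12<p_N<1$, and there is $\varepsilon>0$ such that*

$$p_{c0}\ge p_N+\varepsilon .$$

*For every $p\in(p_N,p_N+\varepsilon)$ the following hold.*

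1. *$m_{\rm NL}(p)>0$, whereas $m(p,0)=0$ and $\lim_{T\downarrow0}m(p,T)=0$.*
2. *For each $a\in(0,1]$ there are $c,T_0>0$ such that $[\langle\mathbf 1(|M|\ge aN)\rangle_T]_p\le2e^{-cN}$ for $0\le T\le T_0$ and all large $L$. In particular,*

$$\Big[\sum_{|M|\ge aN}\frac{g(E_0,M)}{g(E_0)}\Big]_p\le2e^{-cN},\qquad g(E_0)=\sum_Mg(E_0,M).$$

The proof treats FM order as the recovery of a hidden spin configuration from noisy couplings, a task performed optimally on the NL [12]. We show that the ground state ignores a positive density of the couplings, and that ignoring them costs at least as much as lowering $p$ by a fixed amount. The second step adapts the Aizenman–Grimmett enhancement method [13] from percolation to inference. Related comparisons between inference and percolation appear in Refs. [14, 15].

Section 2 sets up the inference problem and the screening patterns. Section 3 converts the loss of information into a shift of $p$. Section 4 applies this shift to the magnetization and proves the Theorem, and section 5 discusses its scope. The patterns are constructed in Appendix A.

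## 2 Planted model and screening

### 2.1 Inference on the Nishimori line

Draw uniform spins $X_i$ and put $z_{ij}=X_iX_j$. Set $J_e=z_e\eta_e$, where the $\eta_e$ are independent with law (2). If $S$ is a Gibbs sample for the couplings $J$, then $(X_iS_i)$ is a Gibbs sample for $\eta$. In this *planted model* the magnetization of the RBIM thus becomes

$$M=\sum_iX_iS_i . \tag{5}$$

The conditional law of $X$ given $J$ is proportional to $\prod_e(1+tJ_ez_e)$, which is the Gibbs measure on the NL.

We consider three versions of the problem, each with a target $\varphi=\pm1$ to be inferred from $J=z\eta$.

* **(a) Periodic lattice.** Here $z$ is as above and $\varphi=X_xX_y$. The sites $x,y$ are called *marked*.
* **(b) Box.** The spins are uniform in a box $\Lambda$ and equal $+1$ outside. The bonds are those touching $\Lambda$, and $\varphi=X_x$ with $x$ marked. Bonds leaving $\Lambda$ have their own parameter $p_0$, which stays fixed when $p$ varies.
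* **(c) Toric code.** On the periodic square lattice, $z$ is uniform among configurations with product $1$ around every plaquette. The target is the product of $z$ along a noncontractible loop. No site is marked.

A *gauge flip* at a site reverses all bond variables at that site. In each version the plaquette products of $z$ equal $1$, the law of $z$ is invariant under gauge flips, and $\varphi$ is invariant under flips at unmarked sites.

We shall often use *data processing*: $\mathbb E[\mathbb E(\varphi\mid\text{data})^2]$ cannot increase when data are discarded or subjected to independent noise.

### 2.2 Screening frames

Let $Q_k=\{-k+1,\dots,k\}^d$. For an integer $w\ge1$ put

$$n=8w+9,\qquad G=Q_{n+8w+4},\qquad G^\circ=Q_{n+8w},\qquad R=Q_{n+4w+4}\setminus Q_{n+4w}.$$

The *core* consists of the bonds with both ends in $Q_n$. The *frame* consists of the other bonds with both ends in $G$. We call $R$ the *middle ring*.

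**Lemma 1.** *There are $w=w(d)$ and couplings $J^*_e=\pm1$ on the frame with the following property. Suppose $J=J^*$ on the frame, all other couplings being arbitrary. If $S$ minimizes $H_J$ for given spins outside $G^\circ$, then $S$ is constant on $R$.*

The proof is in Appendix A, and this $w$ is fixed from now on. The core is more than twice as wide as the frame is thick, which will be essential in section 3.

Place disjoint translates of $G$ in the lattice. Call one *active* if its frame carries the pattern $J^*$. Let $\mathcal U$ be the event that $S$ is constant on each active middle ring. By Lemma 1, every ground state belongs to $\mathcal U$.

For a site $i$ enclosed by an active middle ring, let $\tilde S_i$ be the spin of that ring. For all other sites let $\tilde S_i=S_i$. Write

$$S_i=\tilde S_i\rho_i . \tag{6}$$

On $\mathcal U$, the energy of the bonds touching an enclosed region depends only on $\rho$ in that region. The remaining energy depends only on $\tilde S$. This gives the following at every $T\ge0$.

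**Screening property.** *Under $\langle\,\cdot\mid\mathcal U\rangle_T$, the field $\tilde S$ and the restrictions of $\rho$ to the enclosed regions are independent. The law of $\tilde S$ does not depend on the active cores. The law of $\rho$ in a region depends only on the couplings in its own copy of $G$.*

### 2.3 Hidden couplings

Let $\ell_0=32w+32$. Divide the periodic lattice ($L\ge2\ell_0$), or a box with side lengths at least $\ell_0$, into rectangular *cells* with side lengths in $[\ell_0,2\ell_0)$. Neighboring cells share a face. In each cell place one copy of $G$, leaving at least three layers of sites beyond each of its faces. A cell is *marked* if its interior contains a marked site.

Flag each unmarked cell independently with probability $s$. Hide the core couplings of every cell that is both flagged and active. The observation $\mathcal O$ consists of the flags and the couplings that remain visible. Define

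$$\psi=\mathbb E(\varphi\mid\mathcal O),\qquad F(p,s)=\mathbb E\psi^2=1-\mathbb E(\varphi-\psi)^2 . \tag{7}$$

The flags and the frames, which are always visible, determine which bonds are hidden. Hence the conditional law of $z$ is its prior times $\prod(1+tJ_ez_e)$ over the visible bonds, up to normalization. In version (b), the factors of bonds leaving $\Lambda$ have $2p_0-1$ in place of $t$.

## 3 Ferromagnetic phase boundary and loss of information

In this section we show that hiding the cores shifts the threshold for inference.

**Proposition.** *Let $I\subset(\frac12,1)$ be a compact interval. For all sufficiently small $\varepsilon>0$, depending only on $d$ and $I$,*

$$F(p,1)\le2F(p-\varepsilon,0)\qquad(p,p_0\in I) \tag{8}$$

*in versions (a) and (b). In version (c) the same holds without the factor $2$.*

Fix a compact interval $I'\subset(\frac12,1)$ containing $I$ in its interior, and let $p$ range over $I'$. Below, $C$ denotes positive constants that depend only on $d$ and $I'$.

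### 3.1 Influence of the core couplings

Fix a cell $B$, and let $E_B$ be the set of bonds with both ends in it. Let $\mathcal O_B$ consist of the flags of the other cells and the visible couplings outside $E_B$. Let $\pi$ denote expectation over $z$ given $\mathcal O_B$. For $K\in\{\pm1\}^{E_B}$ put

$$W_K=\prod_{e\in E_B}(1+tK_ez_e),\qquad r(K)=\frac{\pi(\varphi W_K)}{\pi(W_K)} . \tag{9}$$

Thus $r(K)$ is the conditional mean of $\varphi$ when the whole cell is seen to have couplings $K$. Since $|E_B|$ is bounded,

$$C^{-1}\le\pi(W_K)\le C,\qquad \mathbb P(J|_{E_B}=K\mid\mathcal O_B)\ge C^{-1}. \tag{10}$$

For $A\subset E_B$, let $\mathcal K_A$ be the set of $K$ that equal $J^*$ on all frame bonds outside $A$. Define

$$\Delta(A)=\max\{|r(K)-r(K')|:\ K,K'\in\mathcal K_A,\ K=K'\text{ outside }A\}.$$

Then $\Delta(\text{core})$ is the influence of the core behind an intact frame. At the other extreme, $\Delta(E_B)=\max r-\min r$. We compare the two by enlarging $A$ step by step.

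**Lemma 2.** *Let $B$ be unmarked. Then $\Delta(A')\le C\Delta(A)$ for $A\subset A'\subset E_B$ in each of the following cases.*

* *(i) $A'=A\cup\{e\}$, where $e$ touches an interior site of $B$ whose other bonds all lie in $A$.*
* *(ii) $A'=A\cup\{e\}$, where $e$ belongs to a plaquette whose other three bonds lie in $A$.*
* *(iii) $A'=A\cup\{e_2,e_3\}$, where $e_1,\dots,e_4$ are the consecutive bonds of a plaquette, $e_1,e_4\in A$, and $e_2,e_3$ are not frame bonds.*

*Proof.* (i) Let $v$ be the interior site. Both $\pi$ and $\varphi$ are invariant under the gauge flip at $v$, hence so is $r$. Take two members of $\mathcal K_{A'}$ that agree outside $A'$. By flipping at $v$ where necessary, give them a common value on $e$, equal to $J_e^*$ if $e$ is a frame bond. They now lie in $\mathcal K_A$ and agree outside $A$.

(ii) Consider a class of members of $\mathcal K_{A'}$ that agree outside $A'$, and choose $K_0\in\mathcal K_A$ in this class. Since $z_e$ is a product of three variables in $A$, the factor $\prod_{f\in A'}(1+tK_fz_f)$ is a bounded function of $(z_f)_{f\in A}$. The products $\prod_{f\in A}(1\pm tz_f)$ form a basis for such functions, and $t$ is bounded away from zero. Every $K$ in the class therefore satisfies

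$$W_K=\sum_{K'}c_{K'}W_{K'},\qquad|c_{K'}|\le C,$$

where $K'$ runs over the configurations equal to $K_0$ outside $A$. Multiplying by $\varphi-r(K_0)$ and applying $\pi$ gives

$$\big(r(K)-r(K_0)\big)\pi(W_K)=\sum_{K'}c_{K'}\big(r(K')-r(K_0)\big)\pi(W_{K'}).$$

By (10), $|r(K)-r(K_0)|\le C\Delta(A)$.

(iii) Here $\mathcal K_{A'}=\mathcal K_A$. Fix the values of a member of this set outside the plaquette. All sixteen completions lie in $\mathcal K_A$. Let $\mu$ be $\pi$ reweighted by the factors of $W_K$ outside the plaquette, and normalized. Write $z_j=z_{e_j}$ and $K_j=K_{e_j}$. For $a,b=\pm1$ set

$$U_{ab}=(1+taz_2)(1+tbz_3),\qquad D_{ab}=\mu(U_{ab}),\qquad r_{ab}=\mu(\varphi U_{ab})/D_{ab}.$$

The number $r_{ab}$ is a weighted average of the four values $r(K)$ with $(K_2,K_3)=(a,b)$. It is thus within $\Delta(A)$ of each of them. It suffices to prove that

$$\Omega:=\max r_{ab}-\min r_{ab}\le C\Delta(A),$$

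because changing first $K_2,K_3$ and then the bonds of $A$ gives $\Delta(A')\le\max\Omega+3\Delta(A)$.

For every $K_1,K_4$ we have

$$\big|\mu\big((\varphi-r_{ab})U_{ab}(1+tK_1z_1)(1+tK_4z_4)\big)\big|\le16\Delta(A).$$

Multiply the expression inside the modulus by $K_1K_4/4t^2$ and sum over $K_1,K_4$. Since $z_1z_4=z_2z_3$, this gives

$$\big|\mu\big((\varphi-r_{ab})U_{ab}\,z_2z_3\big)\big|\le C\Delta(A). \tag{11}$$

Put $\alpha=(t^{-1}+t)/2$ and $\gamma=(t^{-1}-t)/2$. For $z=\pm1$,

$$z(1+taz)=a\big[\alpha(1+taz)-\gamma(1-taz)\big].$$

Use this for both $z_2$ and $z_3$ in (11). Label $(a,b)=(+,+),(+,-),(-,-),(-,+)$ by $i=1,2,3,4$ modulo $4$. After division by $\gamma$, (11) becomes $|\xi_i|\le C\Delta(A)$, where

$$\xi_i=\alpha\sum_{j=i\pm1}D_j(r_i-r_j)-\gamma D_{i+2}(r_i-r_{i+2}).$$

By antisymmetry $\sum_iD_i\xi_i=0$. The quantity $\mathcal Q=\sum_iD_ir_i\xi_i$ is therefore at most $C\,\Omega\,\Delta(A)$. Explicitly,

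$$\mathcal Q=\alpha\sum_{i=1}^4D_iD_{i+1}(r_i-r_{i+1})^2-\gamma\sum_{i=1}^2D_iD_{i+2}(r_i-r_{i+2})^2 .$$

We now bound $\mathcal Q$ from below. Let $\chi=\mu(z_2z_3)$, so that

$$P=D_1+D_3=2(1+t^2\chi),\qquad P'=D_2+D_4=2(1-t^2\chi).$$

Let $\bar r,V$ be the mean and variance of $(r_1,r_3)$ with weights $D_1/P,D_3/P$. Define $\bar r',V'$ likewise for $(r_2,r_4)$. The first sum in $\mathcal Q$ equals $PP'[V+V'+(\bar r-\bar r')^2]$, and the second equals $P^2V+P'^2V'$. Moreover $\alpha P'-\gamma P=2t(1-\chi)$ and $\alpha P-\gamma P'=2t(1+\chi)$. Hence

$$\mathcal Q=2t(1-\chi)PV+2t(1+\chi)P'V'+\alpha PP'(\bar r-\bar r')^2 . \tag{12}$$

A gauge flip of $z$ at the end of $e_2$ not shared with $e_3$ reverses $z_2z_3$. It changes the $\mu$-weight of any configuration by a factor of at most $C$, so $|\chi|\le1-C^{-1}$. Also $C^{-1}\le D_i\le4$. Equation (12) now gives $\mathcal Q\ge\Omega^2/C$, and therefore $\Omega\le C\Delta(A)$. ∎

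Rule (iii) cannot be used inside the frame. The next proof crosses the frame with rules (i) and (ii) alone.

**Lemma 3.** *In every unmarked cell, $\Delta(E_B)\le C\Delta({\rm core})$.*

*Proof.* It is enough to reach $E_B$ from the core by the rules of Lemma 2, since at most $|E_B|$ steps are needed. We refer to $x_d$ as the height.

*Crossing the frame.* Define the layers

$$P_h=\{-(n-h)+1,\dots,n-h\}^{d-1}\times\{n+h\}.$$

The layer $P_0$ is the top face of $Q_n$. Suppose $A$ contains all bonds within $Q_n\cup P_1\cup\dots\cup P_h$. A site of $P_h$ lying below $P_{h+1}$ has all its bonds in $A$ except the upward one, which rule (i) adds. Rule (ii) then adds the bonds within $P_{h+1}$. Continue to $h=8w+7$, where the layer has side $4$. The last three layers lie above $G$. Thus $A$ contains all bonds of a cube of $3^d$ sites above $G$.

*Surrounding the frame.* Such a cube can be moved by one lattice step, provided the new cube lies in $B\setminus G$. Indeed, rule (i) adds the forward bond at the center of its front face. Suppose the forward bond at a site $u$ of that face lies in $A$, and let $u'$ be a neighbor of $u$ in the face. Rule (iii) adds the forward bond at $u'$ and the bond joining the two forward neighbors. Repeating this over the face adds every bond of the new cube.

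The parts of $B$ beyond the $2d$ faces of $G$ are slabs at least three sites thick. Two slabs with different normal axes have a cube of $3^d$ sites in common. Moving the cube therefore fills all the slabs. Every bond of $B$ with both ends outside $G$ lies in one of them.

*Filling the frame.* Suppose $A$ contains all bonds of $B$ with both ends above height $h$. This holds when $h$ is the height of the top of $G$. Rule (i), applied at height $h+1$, adds the missing vertical bonds between heights $h+1$ and $h$. Rule (ii) adds the horizontal bonds at height $h$. Lowering $h$ until it has passed the bottom of $G$ gives $A=E_B$. ∎

### 3.2 Differential inequality

*Proof of the Proposition.* We write $r_B$ and $\Delta_B$ to indicate the cell.

Let $\hat r_B$ be the conditional mean of $\varphi$ when $B$ is flagged. Differentiating the law of the flags, and using orthogonality of conditional expectations, gives

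$$-\partial_sF=\sum_{B\text{ unmarked}}\mathbb E(r_B-\hat r_B)^2 .$$

Given $\mathcal O_B$, the value of $\hat r_B$ is the same for all $K\in\mathcal K_{\rm core}$. For at least one such $K$ it differs from $r_B(K)$ by $\Delta_B({\rm core})/2$ or more. By (10) and Lemma 3,

$$-\partial_sF\ge C^{-1}\sum_{B\text{ unmarked}}\mathbb E\,\Delta_B(E_B)^2 . \tag{13}$$

Next regard $\psi$ as a function of the flags and of $J$. Let $\psi^e$ be its value after $J_e$ is reversed. Because $\psi$ minimizes $\mathbb E(\varphi-\psi)^2$ among functions of $\mathcal O$, it may be held fixed when (7) is differentiated in $p$. Differentiating the law of $\eta$ gives

$$\partial_pF=\frac1t\sum_e\mathbb E\big[(\varphi-\psi^e)^2-(\varphi-\psi)^2\big]=\frac1t\sum_e\mathbb E\big[(\psi-\psi^e)(2\varphi-\psi-\psi^e)\big].$$

Every bond in this sum lies in some cell $B$. Condition on $\mathcal O_B$, the flag of $B$ and $J|_{E_B}$. This fixes $\psi$ and $\psi^e$, and replaces $\varphi$ by $r_B$. All three numbers lie between $\min r_B$ and $\max r_B$. Consequently

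$$\partial_pF\le C\sum_B\mathbb E\,\Delta_B(E_B)^2 . \tag{14}$$

There are at most two marked cells. They are never flagged, so for them $r_B=\psi$. By (10),

$$\mathbb E\,\Delta_B(E_B)^2\le4\,\mathbb E\max_Kr_B(K)^2\le CF .$$

Combining this with (13) and (14), we obtain a constant $C_*=C_*(d,I')$ such that

$$\partial_pF\le C_*(-\partial_sF+F). \tag{15}$$

Take $\varepsilon\le1/(2C_*)$, small enough that $I-\varepsilon\subset I'$. For $0\le u\le1$ let $f(u)=F(p-\varepsilon u,1-u)$. Since $-\partial_sF\ge0$,

$$f'\ge(1-\varepsilon C_*)(-\partial_sF)-\varepsilon C_*f\ge-f/2 .$$

Thus $f(0)\le e^{1/2}f(1)$, which implies (8). In version (c) there are no marked cells. The term $F$ is then absent from (15), and $f'\ge0$. ∎

### 3.3 Finite-size correlations and decoding

The Proposition already gives an inequality for finite periodic systems.

**Corollary 1.** *For $p\in I$, $L\ge2\ell_0$ and all sites $x,y$,*

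$$\big[\langle S_xS_y\rangle_0\big]_p^2\le2\,\big[\langle S_xS_y\rangle_{T_{\rm NL}(p-\varepsilon)}\big]_{p-\varepsilon}. \tag{16}$$

*Proof.* Use version (a) with $s=1$, and apply the screening property to the unmarked cells. It shows that $\Gamma=\langle S_xS_y\rangle_0$, computed with the planted couplings, is a function of $\mathcal O$. The left side of (16) is therefore $(\mathbb E\varphi\Gamma)^2=(\mathbb E\psi\Gamma)^2\le F(p,1)$. At $s=0$, $\psi$ is the correlation on the NL and $\mathbb E\varphi\psi=F$. So the right side equals $2F(p-\varepsilon,0)$. ∎

For the toric code with independent bit flips of probability $1-p$ and perfect syndromes, decoding amounts to inferring both loop products in version (c) [16]. The minimum-weight decoder picks a minimizer $\hat z$ of $-\sum_eJ_e\hat z_e$ among configurations with trivial plaquette products. We let it break ties uniformly. Let $p_{\rm MW}$ and $p_{\rm opt}$ be the infima of those $p$ at which this decoder and the optimal decoder, respectively, succeed with probability tending to one.

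**Corollary 2.** $p_{\rm MW}>p_{\rm opt}$.

*Proof.* One has $p_{\rm MW}<1$ [16]. The percolation argument recalled in section 4.1 gives $p_{\rm MW}\ge p_{\rm opt}>\frac12$. Choose $I$ with $p_{\rm MW}$ in its interior.

Within a cell, $\hat z_{ij}=S_iS_j$ for some spins $S$, so Lemma 1 and the screening property apply. Evaluating the loop products along cell boundaries shows that the law of the decoded products depends on $J$ only through $\mathcal O$ at $s=1$. If the decoder succeeds at $p\in I$, then $F(p,1)\to1$ for both loops. By the Proposition, $F(p-\varepsilon,0)\to1$. The sign of $\psi$ then recovers both products at $p-\varepsilon$ with probability tending to one. Hence $p_{\rm opt}\le p_{\rm MW}-\varepsilon$. ∎

## 4 Ground state and reentrance

Inequality (16) takes $T\to0$ before $L\to\infty$. To treat the opposite order, and to control $g(E_0,M)$, we need estimates on the exponential scale.

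### 4.1 Magnetization on the Nishimori line

Consider version (b) on the cube $\{-k,\dots,k\}^d$, with $p_0=p$ and nothing hidden. Put

$$q_k(p)=\mathbb E\big[\mathbb E(X_0\mid J)^2\big]=\big[\langle S_0\rangle^+_{T_{\rm NL}}\big]_p ,$$

where $+$ denotes plus boundary conditions. Revealing arbitrary boundary values of $X$ is gauge equivalent to this case. By data processing, $q_k(p)$ is nondecreasing in $p$ and nonincreasing in $k$. Let $q(p)=\lim_kq_k(p)$.

Data processing also gives $[\langle S_i\rangle^+]_p\ge q(p)$ at every site of any box. By Jensen's inequality, $[\ln\langle e^{\lambda M}\rangle^+]_p\ge\lambda Nq(p)$. Passing to periodic boundary conditions changes the left side by $O(L^{d-1})$. Therefore

$$q(p)\le m_{\rm NL}(p). \tag{17}$$

Two standard arguments show that $q$ has a nontrivial threshold. First [14], each coupling can be generated by reporting $z_e$ with probability $t$ and a fair coin otherwise. Even if one is told which bonds are truthful, $X_0$ is unbiased unless they connect the origin to the boundary. So $q(p)=0$ for $t<1/(2d-1)$.

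Second, following the quenched Peierls argument [17], let $\mathcal C$ be a contour. The Gibbs probability that all its bonds join opposite spins is at most

$$\min\big(1,e^{-2\sum_{e\in\mathcal C}J_e/T}\big)\le e^{-\sum_{e\in\mathcal C}J_e/T}.$$

On the NL the disorder average of this bound is $(2\sqrt{p(1-p)})^{|\mathcal C|}$. The number of contours around the origin grows at most exponentially with their size. Hence $q(p)>0$ for $p$ near $1$.

### 4.2 Magnetization-resolved weight of low-lying states

Put $\theta(T)=(2e^2)^{|G|}e^{-2/T}$, with $\theta(0)=0$.

**Lemma 4.** *Let $p\in I$, $k\ge1$, $\ell>\ell_0$, $0<\lambda\le1$ and $\theta(T)\le\frac12$. For $L\ge2\ell+2$,*

$$\frac1N\ln\big[\langle e^{\lambda M}\rangle_T\big]_p\le\lambda\Big(\sqrt{2q_k(p-\varepsilon)}+\frac{d(2k+3)}{\ell}\Big)+\lambda^2(2\ell)^d+2\theta(T). \tag{18}$$

*For arbitrary $p$ and $T$, the same bound holds with $\sqrt{q_k(p)}$ as the square root and without the term $2\theta(T)$.*

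*Proof.* We work in the planted model, with $M$ given by (5). Remove a set $\mathcal W$ of coordinate hyperplanes so that the remaining sites form nonadjacent boxes $\Lambda$, with between $\ell$ and $2\ell$ sites per side. Then $|\mathcal W|\le dN/\ell$ and $|\Lambda|\le v:=(2\ell)^d$. Divide each box into cells, and hide every active core.

*Conditioning on $\mathcal U$.* For $T>0$, consider the measure proportional to $e^{-H_J/T+\lambda M}$. Condition on all spins outside $G^\circ$ in one active cell. By Lemma 1, a configuration with a nonconstant middle ring lies at least $2$ above the conditional minimum of $H_J$. There are at most $2^{|G|}$ configurations, and $\lambda M$ varies among them by at most $2|G|$. The ring is thus nonconstant with conditional probability at most $\theta$.

Applying this to one ring after another shows that $\mathcal U$ has probability at least $(1-\theta)^N\ge e^{-2\theta N}$. Restricting the zero-field partition function to $\mathcal U$ only lowers it. Hence

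$$\langle e^{\lambda M}\rangle_T\le e^{2\theta N}\langle e^{\lambda M}\mid\mathcal U\rangle_T . \tag{19}$$

At $T=0$ this is an equality. From now on $S$ is sampled from $\langle\,\cdot\mid\mathcal U\rangle_T$, and $M=\sum_i\tilde S_i\rho_iX_i$.

*Independence of the boxes.* Let $\mathcal G$ consist of the visible couplings and $X|_{\mathcal W}$. To each box attach the spins $X|_\Lambda$, the variables $\rho|_\Lambda$ and the couplings touching $\Lambda$. Given $X|_{\mathcal W}$, these collections are independent. They remain independent given $\mathcal G$, because the hiding is done box by box. By the screening property, further conditioning on $\tilde S$ does not change their joint law.

We use Hoeffding's lemma [18]: if $|Y|\le y$, then $\mathbb Ee^{\lambda Y}\le e^{\lambda\mathbb EY+\lambda^2y^2/2}$. Put $\zeta_i=\mathbb E(\rho_iX_i\mid\mathcal G)$. Applying the lemma in each box, with $\sum_\Lambda|\Lambda|^2\le vN$, gives

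$$\mathbb E(e^{\lambda M}\mid\mathcal G,\tilde S)\le\exp\Big(\lambda|\mathcal W|+\lambda\sum_{i\notin\mathcal W}|\zeta_i|+\tfrac12\lambda^2vN\Big).$$

Given $X|_{\mathcal W}$, the sums $\sum_{i\in\Lambda}|\zeta_i|$ are again independent. Their laws do not depend on $X|_{\mathcal W}$, since these spins can be absorbed into the couplings leaving $\Lambda$. A second application of the lemma yields

$$\ln\mathbb Ee^{\lambda M}\le\lambda|\mathcal W|+\lambda\sum_{i\notin\mathcal W}\mathbb E|\zeta_i|+\lambda^2vN . \tag{20}$$

*A single site.* Let $\mathcal G_i$ be $\mathcal G$ together with the core of the cell whose interior contains $i$, if there is one. By screening, $\mathbb E(\rho_i\mid X,J)$ is a function of $\mathcal G_i$, of modulus at most one. Therefore

$$\mathbb E|\zeta_i|\le\mathbb E\big|\mathbb E(X_i\mid\mathcal G_i)\big|\le\sqrt{F(p,1)}\le\sqrt{2F(p-\varepsilon,0)} .$$

Here $F$ refers to version (b) in the box containing $i$, with marked site $i$ and $p_0=p$.

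Suppose the cube of radius $k+1$ around $i$ lies in this box. Revealing $X$ outside the cube of radius $k$ shows that $F(p-\varepsilon,0)\le q_k(p-\varepsilon)$. The other sites form a fraction at most $2d(k+1)/\ell$, and for them we use $|\zeta_i|\le1$. Inserting these bounds in (20) and using (19) proves (18).

For the last assertion, repeat the argument with nothing hidden and no conditioning on $\mathcal U$, taking $\tilde S=S$ and $\rho=1$. ∎

### 4.3 Proof of the Theorem

By Jensen's inequality, (18) also bounds the quenched average in (4). Use the last assertion of Lemma 4, and let $\lambda\to0$, $\ell\to\infty$ and $k\to\infty$ in this order. This recovers Nishimori's inequality in the form

$$m(p,T)^2\le q(p). \tag{21}$$

By (17) and (21), $m_{\rm NL}(p)>0$ exactly when $q(p)>0$. Section 4.1 then shows that $\frac12<p_N<1$, that $q=0$ below $p_N$, and that $m_{\rm NL}>0$ above $p_N$.

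Now divide (18) by $\lambda$, and either set $T=0$ or let $T\downarrow0$. Taking the same three limits gives a shifted inequality,

$$\max\Big\{m(p,0),\ \limsup_{T\downarrow0}m(p,T)\Big\}^2\le2q(p-\varepsilon)\le2m_{\rm NL}(p-\varepsilon),\qquad p\in I. \tag{22}$$

Choose $I$ with $p_N$ in its interior, and $\varepsilon$ so small that $p_N+\varepsilon\in I$. The right side of (22) vanishes for $p_N\le p<p_N+\varepsilon$, while (21) covers $p<p_N$. This proves $p_{c0}\ge p_N+\varepsilon$ and statement 1.

For statement 2, note that $q(p-\varepsilon)=0$. Choose $k$ and then $\ell$ so that the bracket in (18) is at most $a/4$. Take $\lambda=a/(4(2\ell)^d)$, and choose $T_0$ with $2\theta(T_0)\le\lambda a/4$. For $T\le T_0$, Markov's inequality gives

$$\big[\langle\mathbf 1(M\ge aN)\rangle_T\big]_p\le e^{-\lambda aN}e^{3\lambda aN/4}=e^{-\lambda aN/4}.$$

Spin-flip symmetry gives the same bound for $M\le-aN$. ∎

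## 5 Discussion

We have proved that the FM boundary of the $\pm J$ RBIM is not vertical down to zero temperature in any dimension $d\ge2$. For $p$ slightly above $p_N$, the order present on the NL is lost as $T\to0$, whether this limit is taken before or after the thermodynamic limit. The separation of $p_{c0}$ from $p_N$ found numerically in Ref. [8] therefore holds independently of any finite-size scaling assumption.

The mechanism is local. Frustration can freeze a ring of spins under all boundary conditions, and the ground state outside the ring then ignores the couplings in the core. By Lemma 3, those couplings retain an influence on the NL comparable to that of any bond nearby. The construction needs the short loops of the lattice, so it does not conflict with the vertical boundary of the Sherrington–Kirkpatrick model [10].

The result has three limitations. First, active frames are very rare, so the $\varepsilon$ obtained here is far below the numerical gap in Table 1. Second, we prove that $m(p,T)\to0$ as $T\downarrow0$, but not that it vanishes at a fixed positive temperature, as it does on the decorated lattice of Ref. [10]. The obstacle is the term $2\theta(T)$ in (18), which reflects imperfect screening at $T>0$. Third, the argument does not determine the order of the transition at $p_{c0}$. It is compatible both with the quasi-first-order scenario of Ref. [8] and with a continuous transition [5, 19].

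## Appendix A. Construction of the frame

Here we prove Lemma 1. A bond is *broken* if its two spins differ. For an integer $x$ let $|x|_*=\max(x,1-x)$. The *shell* $\Sigma_k=Q_k\setminus Q_{k-1}$ consists of the sites with $\max_\nu|x_\nu|_*=k$. Every bond lies within one shell or joins two consecutive shells.

### A.1 An inequality on a shell

Let $k\ge4$, and let $\Gamma_k$ be the set of sites of $\Sigma_k$ having at least two coordinates with $|x_\nu|_*\ge k-2$. Suppose $b$ bonds within $\Sigma_k$ are broken. We claim that for some sign $\tau$,

$$\#\{u\in\Gamma_k:S_u\ne\tau\}\le(6+12d^2)\,b . \tag{A1}$$

Put $h=2k$. Two adjacent faces of $\Sigma_k$ unfold into a rectangular grid $P$ with sides at most $2h$. Let $y$ be the number of minority spins in $P$. As in the usual canonical-path argument, join each ordered pair of sites by correcting one coordinate at a time. Each bond is used by at most $h|P|$ pairs. At least $y|P|$ pairs have opposite spins, and each of their paths contains a broken bond. Thus $y\le hb$.

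If $b<h^{d-2}/2$, then $y$ is less than half the size of a face. Adjacent faces then have the same strict majority sign, and hence all faces have a common majority $\tau$. Each face has at most $hb$ spins different from $\tau$. If instead $b\ge h^{d-2}/2$, let $\tau$ be a majority sign of the shell, which has at most $2dh^{d-1}$ sites. In both cases

$$\#\{u\in\Sigma_k:S_u\ne\tau\}\le2dhb . \tag{A2}$$

Each $u\in\Gamma_k$ has one coordinate with $|u_\nu|_*=k$ and another with $|u_{\nu'}|_*\ge k-2$. Assign to $u$ the line of $h$ sites of $Q_k$ through $u$ in direction $\nu'$. This line lies in the shell. If $S_u\ne\tau$, then either the line contains a broken bond or all its spins differ from $\tau$.

At most $b$ lines are of the first kind. Each site lies on at most $d$ lines, so by (A2) at most $2d^2b$ lines are of the second kind. Each line is assigned to at most six sites. This proves (A1).

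### A.2 The couplings

Divide $G\setminus Q_n$ into rings of four shells each,

$$R_j=Q_{n+4j}\setminus Q_{n+4j-4},\qquad j=1,\dots,2w+1 .$$

Each ring is connected, and $R=R_{w+1}$. For $1\le j\le2w$, *seam* $j$ is the set of bonds between $R_j$ and $R_{j+1}$. These are the bonds leaving $Q_k$, where $k=n+4j$.

Call a seam bond *central* if all its transverse coordinates satisfy $|x_\nu|_*\le k-2$, and *marginal* otherwise. On each face, the central bonds form an array of even side $2k-4$. Divide this array into pairs of neighbors. Give one bond of each pair the coupling $J^*=-1$. Give every other frame bond the coupling $J^*=+1$.

Up to a constant, $H_J/2$ is the sum of $J_e$ over the broken bonds. Let $b_j$ be the number of broken bonds within $R_j$, and let $u_j$ be the contribution of seam $j$ to this sum.

The two bonds of a pair are opposite sides of a plaquette. Call its other two sides *rungs*; one lies in each of the adjacent rings. Let $a_j^+$ and $a_j^-$ count the broken rungs in $R_j$ that belong to seams $j$ and $j-1$, respectively. A plaquette always has an even number of broken bonds. A pair therefore contributes zero unless one of its rungs is broken, and it never contributes more than one in modulus. Hence

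$$\big|u_j-\#\{\text{broken marginal bonds of seam }j\}\big|\le a_j^++a_{j+1}^- . \tag{A3}$$

Attach to each rung the plaquette that extends from it one step into its own ring, normal to the face. These plaquettes are vertex disjoint. Those of the seam at $Q_k$ use only the shells $k-1,\dots,k+2$, and those on different faces are separated because only central bonds are paired. A broken rung forces a second broken bond in its attached plaquette, so

$$a_j^++a_j^-\le b_j/2 . \tag{A4}$$

The ends of the marginal bonds lie in $\Gamma_k$ and $\Gamma_{k+1}$, and each site meets at most $d$ seam bonds. Put $\kappa=d(6+12d^2)$. By (A1), for each seam bordering $R_j$ there is a sign such that at most $\kappa b_j$ of its marginal bonds end in $R_j$ at a spin different from that sign.

### A.3 Rigidity of the middle ring

Let $S$ minimize the energy for given spins outside $G^\circ$. Take $1\le i$ and $i+2\le j\le2w+1$. Let $\tau$ be the sign just described for $R_j$ and seam $j-1$, and $\tau'$ the sign for $R_i$ and seam $i$.

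Define $S'$ by setting all spins of $R_{i+1},\dots,R_{j-1}$ equal to $\tau$, and multiplying all spins of $Q_{n+4i}$ by $\tau\tau'$. Only spins in $G^\circ$ are changed. Only the rings $i+1,\dots,j-1$ and the seams $i,\dots,j-1$ change their energy.

By (A3) and (A4), their total contribution to $H_J/2$ in $S$ is at least

$$\tfrac12\sum_{i<l<j}b_l-a_i^+-a_j^- .$$

In $S'$ it is at most $a_i^++a_j^-+\kappa(b_i+b_j)$. Minimality of $S$, together with (A4), gives

$$\sum_{i<l<j}b_l\le(2\kappa+2)(b_i+b_j). \tag{A5}$$

We iterate (A5) as in the hole-filling argument of elliptic regularity [20]. Let $Y_h=\sum_{|l-w-1|\le h}b_l$. Then $Y_h\le(2\kappa+2)(Y_{h+1}-Y_h)$ for $0\le h<w$. Also $Y_w\le d|G|=d(32w+26)^d$. Therefore

$$b_{w+1}=Y_0\le d\,(32w+26)^d\Big(\frac{2\kappa+2}{2\kappa+3}\Big)^{w}.$$

Since $\kappa$ depends only on $d$, the right side is below $1$ for large $w$. For such $w$ no bond within $R$ is broken, and $S$ is constant on $R$. ∎
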